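\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\D}{\Delta}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\el}{\langle}
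\newcommand{\er}{\rangle}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\oo}{\infty}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheoremstyle{slthm}{}{\baselineskip}{\slshape}{\parindent}{\scshape}{.}{ }{}
\theoremstyle{slthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\allowdisplaybreaks

\title[Criticality and mass generation in spin chains]
{Criticality and mass generation in quantum spin chains of arbitrary spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study quantum spin chains of arbitrary spin which are represented by
random loops with weight $n$, where the loops are allowed to cross. For
$n=2$ we prove the massless half of Haldane's conjecture in the following
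form: for every half-odd-integer spin, the Heisenberg antiferromagnet is not
dimerized, its spin gap on $L$ sites has exact order $1/L$, and its
correlations obey power-law bounds from both sides. For every $n\geq3$ and
every spin we prove a uniform spin gap and exponential decay of spin
correlations, together with dimerization when the spin is half an odd
integer. The results also cover ladders of any width and a range of
$O(n)$-invariant chains.
\end{abstract}

\maketitle

\section{Introduction}

Graphical representations are a main source of rigorous information about
criticality in quantum spin chains. For the transverse-field Ising chain,
Bj\"ornberg~\cite{bjo} and Li~\cite{li} introduced s-holomorphic
observables in $\ZZ+i\RR$, and conformal invariance was established
in~\cite{li,li-ma}. The paper~\cite{bjo} ends by pointing to the loop
measures with a general weight $n=\sqrt q$ per loop. By work of Aizenman and
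Nachtergaele~\cite{an} these describe antiferromagnetic chains, the
spin-$\tfrac12$ Heisenberg model being the case $n=2$. It is now known that
this value is a threshold: the loops are critical at $n=2$, whereas for $n>2$
they are exponentially small and the chain dimerizes~\cite{dlm,adw}.

These results rely on planarity, the {\sc fkg}-inequality for random-cluster
measures, and integrability. None of these is available for spin larger than
$\tfrac12$, where the loops cross one another. In this paper we show that the
threshold is nevertheless at $n=2$ for every spin.

Fix integers $n\geq2$ and $m\geq1$, and let $L\geq4$ be even. We place a copy
of $\CC^n$ at each site of $V=\ZZ_L\times\{1,\dotsc,m\}$, and call
$\{x\}\times\{1,\dotsc,m\}$ the \emph{slice} $x$. With
\[
\sT=\sum_{a,b=1}^n|a\er\el b|\otimes|b\er\el a|,\qquad
\sQ=\sum_{a,b=1}^n|a\er\el b|\otimes|a\er\el b|,
\]
the Hamiltonian is $\cH_L=\sum_{x\in\ZZ_L}h_x$, where
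\be\label{ham}
-h_x=\sum_{i,j}J_{ij}\big(u\sT+(1-u)\sQ\big)_{(x,i),(x+1,j)}
+\sum_{i<j}\big(J'_{ij}\sT+J''_{ij}\sQ\big)_{(x,i),(x,j)}.
\ee
We assume throughout that $0\leq u<\tfrac12$, that the couplings are
non-negative and define a connected graph, and that for some $c_0>0$ the
matrix $(J_{ij}-c_0)_{i,j}$ is symmetric and positive semidefinite.
The main examples are these.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Take $u=0$, $J_{ij}\equiv1$ and $J'=J''=0$, and restrict to symmetric
tensors in each slice. For $n=2$ this is, up to constants and a rotation of
every other slice, the Heisenberg antiferromagnet
$\sum_x\mathbf S_x\cdot\mathbf S_{x+1}$ with spin $S=m/2$. For $n\geq3$ it is
Affleck's $SU(n)$ chain of `spin' $m/2$, a lattice version of the
$\CC P^{n-1}$ model at $\theta=m\pi$~\cite{affleck}.
\item Take $u=0$, $J$ the identity matrix, $J'=0$, and $J''$ supported on a
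bipartite graph. This gives the $SU(n)$ antiferromagnets on ladders and
cylinders with $m$ legs.
\item Take $m=1$. This is the $O(n)$-invariant chain of~\cite{ueltschi}. For
$n=3$ it is the spin-1 chain
$-\sum_x[u\,\mathbf S_x\cdot\mathbf S_{x+1}+(\mathbf S_x\cdot\mathbf S_{x+1})^2]$.
\end{enumerate}

Haldane~\cite{haldane} predicted that (a) is massless when $n=2$ and $m$ is
odd. It is known that there is an excited state with energy
$O(1/L)$~\cite{lsm,al}, and that either translation invariance is broken or
correlations decay slowly~\cite{an}. Both statements are compatible with a
massive, dimerized chain, and to our knowledge this possibility has not been
excluded for any $S\geq\tfrac32$. For $n\geq3$ one expects a mass in all
three examples~\cite{affleck,br}. Beyond the planar case $m=1$, $u=0$, this
has been proved for (c) with $n$ large~\cite{bmnu,br}.

To state our results, let $E_L$ be the lowest eigenvalue of $\cH_L$. The
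Hamiltonian commutes with the diagonal action of $SO(n)$, and we call the
invariant vectors \emph{singlets}. The \emph{spin gap} $\D_L$ is the lowest
eigenvalue of $\cH_L-E_L$ on the orthogonal complement of the singlets. The
\emph{charge} is $q=i|2\er\el1|-i|1\er\el2|$, and $q_x$ denotes its sum over
slice $x$. For the Heisenberg chain $q_x=2S^{(3)}_x$, so $\D_L$ is then the
energy needed to change the magnetization. A \emph{limit state} is a weak
limit of ground states of $\cH_L$ along a sequence $L\to\oo$, and $\tau_x$
denotes translation.

\begin{theorem}\label{thm-2}
Let $n=2$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The ground state of $\cH_L$ is unique and the spectral gap above it
equals $\D_L$. Every limit state $\om$ satisfies
$\om(A\,\tau_xB)\to\om(A)\om(B)$ as $x\to\oo$, for all local $A,B$. In
particular there is no dimerization.
\item If $m$ is odd, then there are $c,C>0$ such that
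$c/L\leq\D_L\leq C/L$ for all $L$. Moreover, for every limit state $\om$
there are $c,C,\alpha>0$ such that
\[
c\,x^{-2}\leq-\om(q_0q_x)\leq C\,x^{-\alpha}\quad\mbox{for all odd }x\geq1.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-3}
Let $n\geq3$. There is $c>0$ such that the following hold for all large $L$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The ground state $\el\cdot\er_L$ is unique, it is a singlet, and
$\D_L\geq c$.
\item If $A,B$ are local and the $SO(n)$-average of $A$ vanishes, then
$|\el A\,\tau_xB\er_L|\leq C_{A,B}\,e^{-c|x|}$ for $|x|\leq L/2$.
\end{enumerate}
Moreover, if $m$ is odd then the chain is dimerized:
\begin{enumerate}[label=(\roman*),leftmargin=*,start=3]
\item there is a local self-adjoint $D$ such that
$(-1)^x\om(D\,\tau_xD)\geq\tfrac12$ for all $x$ and all limit states $\om$.
Each limit state is the average of two distinct ground states which are
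interchanged by $\tau_1$.
\end{enumerate}
\end{theorem}

Both theorems remain true after the restriction to symmetric tensors in (a).
Indeed, by Perron--Frobenius the ground state is symmetric, and for $n=2$ so
is the lowest state of any given magnetization.

\subsection*{Outline and main contributions}
Section~\ref{graph-sec} recalls the loop representation, and
Section~\ref{stiff-sec} defines the stiffness of a ground state.
Theorem~\ref{thm-2} is proved in Section~\ref{two-sec}. Its key step is the
triangle inequality~\eqref{ptolemy}, which shows that neutral excitations
cost at least as much as charged ones.

For Theorem~\ref{thm-3}, we show in Section~\ref{cross-sec} that loops are
exponentially small if the stiffness vanishes, and in
Section~\ref{vanish-sec} that it does vanish when $n\geq3$. The idea is the
following. Positive stiffness would make the smoothed charge evolve as a
Brownian motion with a regular drift, so that its fluctuations would be
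independent of the past to high order. But for $n\geq3$ a large loop may be
either charged or neutral. This can be seen in the past and it affects the
fluctuations in the future. The proof is completed in
Section~\ref{three-sec}, and Section~\ref{disc-sec} lists what remains open.

\subsection*{Bibliographical remark}
For $m=1$ and $n=2$, extremality of the limit state and polynomial decay were
recently proved by Ryan~\cite{ryan} using the six-vertex model. The stability
property in Section~\ref{two-sec} is a form of the Lee--Yang theorem of
Asano~\cite{asano} and Suzuki--Fisher~\cite{sf}, expressed in the language
of~\cite{cosw,bbl}. It has been used in~\cite{rt,bglw} to bound spectral gaps
in the presence of an external field.

The classical analog of Theorem~\ref{thm-3}, Polyakov's conjecture for the
planar spin $O(n)$ model, was proved by OpenAI~\cite{oai-on} and by Ding,
Huang and Yang~\cite{dhy}. The latter also regard the model as an $O(2)$
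system with additional loops, and count large loops by complex rotations. Both
proofs use the positive measure on spins in the sphere, which has no
counterpart for~\eqref{ham}. A spatial transfer operator also plays a role in
the computer-assisted proof~\cite{oai-hal} of the gap for $n=2$, $S=1$.

\section{Graphical representation}\label{graph-sec}

Constants $c,C>0$ may change from line to line and may depend on the
parameters in~\eqref{ham}.

\subsection{Loops}
We use the representation of~\cite{toth,an,ueltschi}. On each edge of the
graph, place independent Poisson processes on the time-circle $[0,\beta)$ of
\emph{crosses} and \emph{double bars}, with rates given by the coefficients
of $\sT$ and $\sQ$ in~\eqref{ham}. Both are called \emph{links}, and $\xi$
denotes the configuration of links. A \emph{loop} is traced out by moving
vertically and jumping across each link encountered, keeping the vertical
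direction at a cross and reversing it at a double bar.

In the Lie--Trotter expansion of $\cZ_{L,\beta}=\tr\,e^{-\beta\cH_L}$ each
loop has weight $n$. We write $\PP=\PP_{L,\beta}$ and $\EE$ for the resulting
probability measure. If $n\times n$ matrices are inserted along a loop, its
weight becomes the trace of their product, a matrix being transposed when it
is traversed backwards.

Evaluating the trace in a basis amounts to giving each loop one of $n$
\emph{labels}, uniformly and independently. In the standard basis the label
is a \emph{colour} in $\{1,\dotsc,n\}$. We mostly use the \emph{charge basis}
\[
|\pm\er=\tfrac1{\sqrt2}\big(|1\er\pm i|2\er\big),\ |3\er,\dotsc,|n\er,
\]
in which $q$ is diagonal and $\sT,\sQ$ still have non-negative entries. Two
labels then correspond to the two orientations of the loop, and the other
$n-2$ are neutral. Having fixed a reference orientation of each loop $\ell$,
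we set $\epsilon_\ell=\pm1$ or $0$ accordingly. The charge at a point of
$\ell$ is $\epsilon_\ell$ where $\ell$ runs upwards and $-\epsilon_\ell$
where it runs downwards. Note that $\PP(\epsilon_\ell\neq0\mid\xi)=2/n$.

\subsection{Transfer operators}\label{transfer-sec}
A \emph{slab} of height $t$ is the part of the space--time torus in a
time-interval of length $t$. A \emph{strip} of width $w$ consists of $w$
consecutive slices at all times, together with the adjoining halves of the
links that leave them. A half-link records only its time and its site, and it
has an upper and a lower loose end. Within a slab or a strip we see closed
loops and \emph{arcs}. An arc joining opposite sides is a \emph{crossing},
and $\cN$ denotes the number of crossings. A horizontal (vertical) crossing
of a box is a crossing of the corresponding strip (slab) which stays in the
box.

For a function $f$ of the configuration in a slab, let $\cU_t[f]$ be the
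operator obtained by weighting the expansion of $e^{-t\cH_L}$ with $f$. For a
strip, let $f$ grow at most exponentially in the number of links. Colour the
loose ends, and integrate over the internal links the product of $f$, a factor
$n$ for each loop, and a Kronecker delta for each arc. This gives the kernel,
between the left and right half-links, of an operator on
\[
\bigoplus_{k\geq0}L^2\big(\{0\leq t_1<\dots<t_k<\beta\};
(\CC^m\otimes\CC^n\otimes\CC^n)^{\otimes k}\big).
\]
Two half-links are joined by the matrix
$\mathsf G=J\otimes(u\sT+(1-u)\one)$, which is positive semidefinite because
$u\leq\tfrac12$. This is reflection positivity~\cite{fils,ueltschi}. We
multiply the kernel on both sides by $\bigoplus_k(\mathsf G^{1/2})^{\otimes k}$
and call the result $\cS_w[f]$.

For both kinds of operators, juxtaposition corresponds to multiplication, and
closing up the torus to taking the trace. The kernel with $k+k'$ half-links
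is at most $e^{C\beta}C^{k+k'}$, so for $\beta\geq1$ the Hilbert--Schmidt
norm satisfies
\be\label{hs}
\|\cS_w[f]\|_2\leq e^{C\beta},
\ee
with $C$ depending on $w$ and on the growth of $f$. We may also insert
matrices along the arcs. Taking the adjoint corresponds to reflection combined
with complex conjugation. In particular $\cS_1[1]$ is self-adjoint, and with
$\Lambda=\|\cS_1[1]\|$ we have
$\cZ_{L,\beta}=\tr\,\cS_1[1]^L\geq\Lambda^L\geq1$.

\subsection{Gaussian domination}
Let $Y=\sum_xF_xq_x$ with $F$ real, and write $g_x=F_{x+1}-F_x$. Since $h_x$
commutes with $q_x+q_{x+1}$, Taylor's formula gives
\be\label{twist}
\big\|e^{\theta Y}\cH_Le^{-\theta Y}-\cH_L-\theta[Y,\cH_L]\big\|
\leq C|\theta|^2\textstyle\sum_xg_x^2,
\ee
provided that $|\theta|\max|g_x|\leq1$ or that $\theta$ is imaginary. For real
$\theta$ the term $\theta[Y,\cH_L]$ is anti-Hermitian.

Let $\sz=|1\er\el1|-|2\er\el2|=|+\er\el-|+|-\er\el+|$. For $\zeta\geq0$ let
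$\cH_L^\zeta=\cH_L-\zeta\sum_{v\in V}\sz_v$, with lowest eigenvalue
$E_L^\zeta$. For all real $(b_x)$ we have
\be\label{gd}
\sum_xb_x(q_x+q_{x+1})\leq\cH^\zeta_L-E^\zeta_L+C\sum_xb_x^2.
\ee
Indeed, $\mathsf G$ acts as $(1-2u)J$ on antisymmetric tensors, and
$\bar q=-q$. Hence, for $c>0$ small,
$\cH'=\cH^\zeta_L-c\sum_x(q_x+q_{x+1})^2$ consists of real single-slice terms
and of terms $-O\otimes\bar O$ between adjacent slices. For such $\cH'$, the
Gaussian domination theorem of Dyson, Lieb and
Simon~\cite[Section~4]{dls} says that the lowest eigenvalue of
$\cH'+c\sum_x(q_x+q_{x+1}-b_x)^2$ is smallest when $b=0$. (All matrices are
real in the charge basis with $|+\er,|-\er$ interchanged on every other
slice.) Expanding the square gives~\eqref{gd}.

The next lemma uses the complex rotations of~\cite{ms,kt}.

\begin{lemma}\label{ms-lem}
There is $\alpha>0$ such that the following holds. Let $A$ be local with
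$[\sum_xq_x,A]=kA$ for an integer $k\neq0$, and let $B$ be supported on the
slices $|x|>r$, where $L\geq4r$. Then every normalized ground state $\psi$ of
$\cH_L^\zeta$ satisfies
$|\el\psi,AB\psi\er|\leq C_A\|B\|\,r^{-\alpha}e^{C\zeta r^3}$.
\end{lemma}

\begin{proof}
Let $A$ be supported in $|x|<r_0$; we may assume $r>r_0$. For
$\eps\leq\tfrac12$ and $0\leq t\leq r$, put
\[
\vartheta_x(t)=\eps\log_+\frac{r}{\max(|x|,t,r_0)},\qquad
Y(t)=\tfrac12\sum_x\vartheta_x(t)(q_x+q_{x+1}).
\]
The vector $\Xi=e^{Y(t)}\psi$ is annihilated by
$e^{Y(t)}(\cH_L^\zeta-E_L^\zeta)e^{-Y(t)}$. Taking real parts and
using~\eqref{twist},
\[
\el\Xi,(\cH_L^\zeta-E_L^\zeta)\Xi\er\leq
C\big(\textstyle\sum_x(\vartheta_{x+1}-\vartheta_x)^2+\zeta r^2\big)\|\Xi\|^2.
\]
Since $\dot\Xi=\dot Y\Xi$, it follows from~\eqref{gd} that
\[
\big|\tfrac{d}{dt}\log\|\Xi\|\big|\leq
C\textstyle\sum_x\big[(\vartheta_{x+1}-\vartheta_x)^2+\dot\vartheta_x^2\big]
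+C\zeta r^2.
\]
The same holds with $-Y$ in place of $Y$. As $Y(r)=0$, integration gives
$\|e^{\pm Y(0)}\psi\|\leq r^{C\eps^2}e^{C\zeta r^3}$. Finally,
$e^{\pm Y(0)}ABe^{\mp Y(0)}=(r/r_0)^{\pm\eps k}AB$. The claim follows on
choosing the appropriate sign and taking $\eps$ small.
\end{proof}

\section{Stiffness}\label{stiff-sec}

\subsection{Definition}
Let $\cG$ be the set of translation-invariant ground states of the infinite
chain. These are exactly the translation-invariant states which minimize
$\om(h_0)$, see~\cite[Section~6.2.7]{brat}. Thus $\cG$ is compact and convex,
and its extreme points are ergodic. Given $\om\in\cG$, we write $\Om$ for the
{\sc gns} vector and $H\geq0$ for the {\sc gns} Hamiltonian, so $H\Om=0$. The
real-time dynamics is denoted $\alpha_t$. By the Lieb--Robinson
bound~\cite{lr,nsy}, if $A$ is local then $\alpha_t(A)$ is within
$C_Ae^{v|t|-r}$ in norm of an observable supported in $[-r,r]$. The current
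is $j_x=i[h_x,q_{x+1}]$, so that $i[H,Y]=\sum_xg_xj_x$.

Fix a smooth function $f$ with compact support in $(-1,1)$ and
$\int(f')^2=1$. From now on, unless otherwise stated,
\be\label{Y-def}
Y=Y_N=\sum_xf(x/N)\,q_x.
\ee
Then $N\sum_xg_x^2\to1$. Define a measure $\mu_N$ on $[0,\oo)$ by
\[
\int\varphi\,d\mu_N=2N\el Y\Om,H\varphi(H)Y\Om\er,
\]
and let $\tilde\mu_N$ be its image under $E\mapsto NE$.

\begin{proposition}\label{mu-prop}
The measures $\mu_N$ converge weakly to a finite measure $\mu_\om$. Writing
$\kappa=\mu_\om(\{0\})$, we have for all $r>0$ that
\be\label{mu-gauss}
\limsup_{N\to\oo}\Big|\int e^{-rE^2}\tilde\mu_N(dE)-\kappa\Big|\leq Cr.
\ee
Hence every vague limit of the $\tilde\mu_N$ has total mass $\kappa$ and a
finite second moment.
\end{proposition}

\begin{definition}
The number $\kappa=\kappa(\om)$ is called the stiffness, or Drude weight, of
$\om$.
\end{definition}

\begin{proof}[Proof of Proposition~\ref{mu-prop}]
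For any $Y=\sum_xF_xq_x$ with $F$ finitely supported,
\be\label{d-eq}
2\el Y\Om,H\cos(tH)Y\Om\er=\om\big([\alpha_t(Y),[H,Y]]\big)
=\int_{-\pi}^\pi|\hat g(p)|^2d(p,t)\frac{dp}{2\pi},
\ee
where
\[
d(p,t)=-i\,\om([q_1,j_0])
-i\sum_x\cos(px)\int_0^t\om\big([\alpha_s(j_x),j_0]\big)ds.
\]
The left side of~\eqref{d-eq} has its largest modulus at $t=0$. Letting
$|\hat g|^2$ concentrate at $\pm p$, we get $|d(p,t)|\leq d(p,0)\leq C$. By the
Lieb--Robinson bound, the terms with $|x|>2v|t|+1$ have a sum which is bounded
together with its second $p$-derivative, uniformly in $t$. The remaining terms
therefore form a bounded, even trigonometric polynomial of degree at most
$2v|t|+1$, and Bernstein's inequality gives
\be\label{bern}
|d(p,t)-d(0,t)|\leq Cp^2(1+t^2).
\ee

For $Y$ as in~\eqref{Y-def} we have $N\int p^2|\hat g|^2dp\leq CN^{-2}$. So the
cosine transform of $\mu_N$ converges pointwise to the continuous function
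$d(0,t)$, which proves weak convergence. Moreover
\[
\Big|\int\cos(tE)\,\tilde\mu_N(dE)-\int\cos(NtE)\,\mu_\om(dE)\Big|
\leq Ct^2+o(1),
\]
with $o(1)$ uniform in $t$. Integrating against the centred Gaussian density
with variance $2r$ gives~\eqref{mu-gauss}. The last claim follows on letting
$r\to0$.
\end{proof}

\subsection{Twisted Hamiltonians}
For $a\in\CC$ let
\[
\cH_L(a)=\sum_xe^{aq_{x+1}}h_xe^{-aq_{x+1}}.
\]
Let $R$ be local and self-adjoint, commuting with the total charge, and write
$\mathbf R=\sum_x\tau_xR$. The commutator series gives, for small $|a|$ and
uniformly in $L$,
\be\label{expand}
e^{a\mathbf R}\cH_L(a)e^{-a\mathbf R}
=\cH_L+ia\sum_x\tau_xI_R-\frac{a^2}2\sum_x\tau_xK_R+O(L|a|^3).
\ee
Here $I_R$ and $K_R$ are local and self-adjoint, with
\[
-K_R=[q_1,[q_1,h_0]]+2[\mathbf R,[q_1,h_0]]+[\mathbf R,[\mathbf R,h_0]].
\]

\begin{lemma}\label{corr-lem}
For all $T,\eps>0$ there is $R$ as above such that
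\[
\Big|\om(K_R)-\int\frac{\mu_\om(dE)}{1+T^2E^2}\Big|\leq\eps
\quad\mbox{for all }\om\in\cG.
\]
\end{lemma}

\begin{proof}
First take $R=\int_0^\oo e^{-t/T}\alpha_t(j_0)dt$, which has exponentially
decaying tails. With $Z=\sum_xg_x\tau_xR$ we have
$(Y+Z)\Om=(1-iTH)^{-1}Y\Om$. By the Jacobi identity and the invariance of
$\om$ under the dynamics, $\om([Y,[Z,H]])=\om([Z,[Y,H]])$. Since $g$ varies
slowly, it follows that
\[
\om(K_R)=\lim_{N\to\oo}N\om\big([Y+Z,[H,Y+Z]]\big)
=\int\frac{\mu_\om(dE)}{1+T^2E^2}.
\]
Now replace $R$ by its normalized partial trace onto a long interval. This
changes $K_R$ by at most $\eps$ in norm.
\end{proof}

For real $a$, let $E_L(a)$ be the least real part of an eigenvalue of
$\cH_L(a)$, and put
\[
\phi(a)=\limsup_{L\to\oo}\big(E_L-E_L(a)\big)/L.
\]
Since $E_L(a)$ is at least the lowest eigenvalue of the Hermitian part,
$\phi(a)\leq Ca^2$ for $a$ in any bounded set.

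\begin{lemma}\label{phi-lem}
If $\kappa(\om)=0$ for all ergodic $\om\in\cG$, then
$\limsup_{a\to0}\phi(a)/a^2\leq0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{corr-lem}, the integral appearing there is a continuous affine
function of $\om\in\cG$. It decreases to $\kappa(\om)$ as $T\to\oo$. So
$\kappa$ is affine and upper semicontinuous, and attains its maximum at an
extreme point. Thus $\kappa\equiv0$, and by Dini's theorem there is, for each
$\eps>0$, an $R$ with $\om(K_R)\leq\eps$ for all $\om\in\cG$.

Let $\om_{L,a}$ be a translation-invariant ground state of
$\cH_L-\tfrac12a^2\sum_x\tau_xK_R$. Taking the Hermitian part
in~\eqref{expand} gives
\[
(E_L-E_L(a))/L\leq\tfrac12a^2\om_{L,a}(K_R)+O(|a|^3).
\]
Also $\om_{L,a}(h_0)\leq E_L/L+O(a^2)$, so all limit points of $\om_{L,a}$ as
$L\to\oo$ and $a\to0$ belong to $\cG$. The claim follows.
\end{proof}

\section{The massless case}\label{two-sec}

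In this section $n=2$, and we prove Theorem~\ref{thm-2}.

\subsection{Stability}
A polynomial is \emph{stable} if it is identically zero, or has no zeros when
all variables lie in the open upper half-plane. We use the following standard
facts~\cite[Sections~2, 3 and Theorem~5.3]{cosw}. Stability is preserved by
products, by limits, by fixing a variable at a real value, and by non-negative
linear combinations of partial derivatives. If $P\not\equiv0$ is stable then
$\mathrm{Im}(\partial_iP/P)\leq0$ on the product of upper half-planes. A
quadratic form with non-negative coefficients is stable if and only if it has
at most one positive eigenvalue.

In particular, if $\sum_{1\leq i<j\leq4}a_{ij}x_ix_j$ is stable and
$a_{ij}\geq0$, then its determinant is non-positive. By Heron's formula this
means that
\be\label{triangle}
\sqrt{a_{12}a_{34}},\ \sqrt{a_{13}a_{24}},\ \sqrt{a_{14}a_{23}}
\mbox{ satisfy the triangle inequalities.}
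\ee

We identify a vector of the charge basis with the set $\s\subseteq V$ of sites
in state $+$. To an operator $K$ we associate the polynomial
\[
P_K(z,w)=\sum_{\s,\s'}K(\s,\s')\prod_{v\in\s}z_v\prod_{v\notin\s'}w_v.
\]

\begin{lemma}\label{stable-lem}
The polynomials of $e^{-t\cH_L}$ and of its partial traces are stable.
\end{lemma}

\begin{proof}
Summing over an index corresponds to applying $\partial_z+\partial_w$ in the
two relevant variables and then setting them to zero. So products and partial
traces preserve stability. The identity at one site has polynomial $z+w$. For
$a,b\geq0$, the two-site operator $\one+a\sT+b\sQ$ has polynomial
\[
(1+a)(z_1z_2+w_1w_2)+(1+b)(z_1w_2+z_2w_1)+(a+b)(z_1w_1+z_2w_2).
\]
This form has eigenvalues $1+a+b$, $-a$, $-b$ and $-1$, so it is stable. The
Lie--Trotter formula completes the proof.
\end{proof}

Let $K=e^{-t(\cH_L-E_L)}$, and let $\s'$ be obtained from $\s$ by replacing
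one element $v$ by $v'\notin\s$. In $P_K$, extract the coefficient which fixes
both arguments of $K$ to agree with $\s$ outside $\{v,v'\}$. What remains is a
stable quadratic form in $z_v,z_{v'},w_v,w_{v'}$. By~\eqref{triangle},
\be\label{ptolemy}
\sqrt{K(\s,\s)K(\s',\s')}-K(\s,\s')\leq
\sqrt{K(\s\cup\s',\s\cup\s')\,K(\s\cap\s',\s\cap\s')}.
\ee

\begin{proof}[Proof of Theorem~\ref{thm-2}(i)]
Taking $b$ constant in~\eqref{gd} shows that $\cH_L-E_L\geq ck^2/L$ on vectors
of total charge $k$. Hence
\be\label{gap-lower}
\D_L\geq c/L,
\ee
and ground states are neutral. Since the graph is connected, Perron--Frobenius
gives a unique ground state $\psi$, which is strictly positive on the neutral
configurations.

Let $\gamma$ be the gap in the neutral sector, and let $\varphi$ range over a
real orthonormal basis of the corresponding eigenspace. For neutral $\s,\s'$,
as $t\to\oo$, the left side of~\eqref{ptolemy} equals
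\[
\tfrac12e^{-t\gamma}\,\psi(\s)\psi(\s')\sum_\varphi
\Big(\frac{\varphi(\s)}{\psi(\s)}-\frac{\varphi(\s')}{\psi(\s')}\Big)^2
+o(e^{-t\gamma}).
\]
The sum is positive for some admissible pair $\s,\s'$, because $\varphi/\psi$
is not constant. The right side of~\eqref{ptolemy} is at most $e^{-t\D_L}$.
Thus $\gamma\geq\D_L$, and the spectral gap equals $\D_L$.

Now let $\om$ be a limit state and let $\Sigma$ be a finite interval of
slices. Let $\varrho$ be any limit point, as $x\to\oo$, of the density
matrices of $\om$ on $\Sigma\cup(\Sigma+x)$. It suffices to show that
$\varrho$ is a tensor product. Write its polynomial as
$P(\mathbf x,\mathbf y)$, where $\mathbf x$ and $\mathbf y$ collect the
variables of the two blocks. It has non-negative coefficients, and it is stable
by Lemma~\ref{stable-lem}. By Lemma~\ref{ms-lem}, $\varrho$ commutes with the
charge of each block. This means that $P$ is homogeneous in $\mathbf x$ and in
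$\mathbf y$ separately.

Fix $\mathbf x$ with positive entries. On the product of upper half-planes,
$\mathbf y\mapsto\partial_{x_i}P/P$ is holomorphic with non-positive imaginary
part. By homogeneity it is real when $\mathbf y$ is purely imaginary, so it is
constant by the open mapping theorem. Thus $\nabla_{\mathbf x}\log P$ does not
depend on $\mathbf y$, and $P$ factorizes as required.
\end{proof}

\subsection{Odd $m$}

\begin{proof}[Proof of Theorem~\ref{thm-2}(ii)]
We apply the twist of~\cite{lsm,al}, improved by Lemma~\ref{corr-lem}. Let
$a=\pm i\pi/L$ and $U=\exp(a\sum_{x=1}^Lxq_x)$. Since $e^{i\pi q_x}=-1$, we
have $U\cH_LU^{-1}=\cH_L(a)$, and $U$ anticommutes with the unit translation on
neutral vectors. So the unit vector $U^{-1}e^{-a\mathbf R}\psi$ is orthogonal
to $\psi$. Averaging its energy over the two signs of $a$, we get
from~\eqref{expand} and part (i) that
\[
\D_L\leq\frac{\pi^2}{2L}\el\psi,K_R\psi\er+O(L^{-2}).
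\]
With $R=0$ this gives $\D_L\leq C/L$. Combined with~\eqref{gap-lower}, it
shows that every limit state has $\om(K_R)\geq c$, with $c$ independent of
$R$. By Lemma~\ref{corr-lem}, $\kappa(\om)\geq c$. Then~\eqref{mu-gauss}, with
a small fixed $r$, gives
\be\label{var-lower}
\om(Y_N^2)\geq\int\frac{\tilde\mu_N(dE)}{2E}\geq c
\quad\mbox{for all large }N.
\ee

Write $s(x)=-\om(q_0q_x)$. For two sites $v,v'$, the loop representation shows
that $|\el q_vq_{v'}\er|$ is at most the probability that they lie on the same
loop, which equals $\el\sz_v\sz_{v'}\er$. So $|s(x)|\leq Cx^{-\alpha}$ by
Lemma~\ref{ms-lem}.

For the lower bound, reflection positivity and $\bar q=-q$ imply that
$(s(x+y+1))_{x,y\geq0}$ is positive semidefinite. As $s(x)\to0$, there is a
finite measure $\rho$ on $(-1,1)$ such that $s(x)=\int z^{x-1}\rho(dz)$ for
$x\geq1$. The sequence $(q_x)$ thus has spectral density
\[
S(p)=\om(q_0^2)-2\int\frac{\cos p-z}{1-2z\cos p+z^2}\,\rho(dz).
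\]
Let $Y=\sum_xb_x(q_x+q_{x+1})$ for a finitely supported $b$. Apply~\eqref{gd},
with $\eps\theta b$ in place of $b$, to the vector $\psi+\eps Y\psi$. Letting
$\eps\to0$ and optimizing over $\theta$ gives
\[
\|Y\psi\|^4\leq C\,\el Y\psi,(\cH_L-E_L)Y\psi\er\textstyle\sum_xb_x^2
\leq C\sum_xg_x^2\sum_xb_x^2.
\]
Hence $S(p)\leq C|p|$ for $|p|\leq1$. In particular $S(0+)=0$, which by
monotone convergence means that $\om(q_0^2)=2\int(1-z)^{-1}\rho(dz)$. Writing
$y=1-z$, we obtain for $0<|p|\leq1$ that
\be\label{S-eq}
S(p)=\int\frac{2(1+z)(1-\cos p)}{(1-z)(1-2z\cos p+z^2)}\,\rho(dz)
\asymp\int\frac{(1+z)\,p^2}{y(y^2+p^2)}\,\rho(dz).
\ee

This has two consequences. Firstly, $\rho(y\leq p)\leq Cp^2$ for all $p>0$.
Secondly, $S(p)\leq C(1+N^2p^2)S(1/N)$ for $|p|\leq1$. The Fourier transform
of $x\mapsto f(x/N)$ is at most $CN(1+N|p|)^{-3}$, so~\eqref{var-lower} gives
$S(1/N)\geq c/N$ for large $N$. By the first consequence, the regions
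$y\leq1/(MN)$ and $y\geq M/N$ contribute at most $C/(MN)$ to the last integral
in~\eqref{S-eq} at $p=1/N$. Fixing $M$ large, we conclude that
$\rho(y\leq M/N)\geq c/N^2$. For large odd $N$ this gives
\[
s(N)\geq(1-M/N)^{N-1}\rho(y\leq M/N)\geq c/N^2.
\]
Since $s$ is non-increasing along the odd integers, the proof is complete.
\end{proof}

\section{Crossings}\label{cross-sec}

In this section $n\geq2$ is arbitrary.

\subsection{A recursion}
For $\lambda\geq0$ define
\[
\begin{split}
\fh(w,\lambda)&=\limsup_{\beta\to\oo}\frac w\beta
\log\frac{\|\cS_w[e^{\lambda\cN}]\|}{\Lambda^w},\\
\fv(t,\lambda)&=\limsup_{L\to\oo}\frac tL
\log\frac{\|\cU_t[e^{\lambda\cN}]\|}{\|e^{-t\cH_L}\|}.
\end{split}
\]
These are finite, by~\eqref{hs} and since a slab has at most $mL$ crossings.
The norm of a self-adjoint Hilbert--Schmidt operator $\cS$ equals
$\lim_k(\tr\,\cS^{2k})^{1/2k}$. Hence $\fh$ and $\fv$ are non-negative and
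convex in $\lambda$, and vanish at $\lambda=0$. If the torus is tiled by an
even number of strips of width $w$, respectively slabs of height $t$, then
\be\label{pressure}
\limsup_{L,\beta\to\oo}\frac1{L\beta}\log\EE\big[e^{\lambda\sum\cN}\big]
\leq\frac{\fh(w,\lambda)}{w^2},\mbox{ respectively }
\frac{\fv(t,\lambda)}{t^2},
\ee
where the sum is over the tiles. This follows from
$\tr\,\cS^{2k}\leq\|\cS\|^{2k-2}\|\cS\|_2^2$ and
$\tr\,\cU^{2k}\leq n^{mL}\|\cU\|^{2k}$.

\begin{proposition}\label{cross-prop}
Fix $\lambda\geq12\log(2n)$. The sequences $\fh(3^j,\lambda)$ and
$\fv(3^j,\lambda)$ are bounded. If $\kappa(\om)=0$ for all ergodic
$\om\in\cG$, then $\fh(3^j,\lambda)\to0$.
\end{proposition}

\begin{proof}
Let $\lambda_0=\log(2n)$. We define two self-adjoint operators for a strip of
width $w$. In $\cS'$ we insert the matrix $2n|1\er\el1|$, called a
\emph{mark}, on each crossing. In $\cS''$ we insert $e^{\lambda q}$ on each
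crossing, read from left to right.

In $\tr\,(\cS')^{2k}$, a loop with $r\geq1$ marks has weight $(2n)^r$. Hence
$\|\cS'\|\leq\|\cS_w[e^{\lambda_0\cN}]\|$. Next, for $L=2kw$ we have
\[
\tr\,(\cS'')^{2k}=\tr\,e^{-\beta\cH_L(\lambda/w)}
\leq n^{mL}e^{-\beta E_L(\lambda/w)},
\]
since in both traces a loop winding $r$ times horizontally has weight
$\tr\,e^{2kr\lambda q}$. As $\cZ_{L,\beta}\geq e^{-\beta E_L}$, this gives
$\|\cS''\|\leq\Lambda^wn^{mw}e^{\beta w\phi(\lambda/w)}$.

Now divide a strip of width $3w$ into thirds, and consider
$\tr\,(\cS'\cS''\cS')^{2k}$. An unmarked loop has weight at least $n$. A
marked loop is cut by its marks into pieces, and its weight is the product
over the pieces of
\[
2n\el1|e^{r\lambda q}|1\er=2n\cosh(r\lambda)\geq ne^{\lambda|r|},
\]
where $r$ is the signed number of times the piece crosses a middle third. Each
crossing of the wide strip begins with a mark in the left third and ends with
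a mark in the right third. It therefore contains a piece leading from the left
third to the right third, and this piece has $|r|=1$. So, configuration by
configuration,
\[
\tr\,\cS_{3w}[e^{\lambda\cN}]^{2k}\leq\tr\,(\cS'\cS''\cS')^{2k}.
\]
It follows that $\|\cS_{3w}[e^{\lambda\cN}]\|\leq\|\cS'\|^2\|\cS''\|$. Using
convexity and $\lambda\geq12\lambda_0$,
\be\label{rec}
\fh(3w,\lambda)\leq6\,\fh(w,\lambda_0)+3w^2\phi(\lambda/w)
\leq\tfrac12\fh(w,\lambda)+3w^2\phi(\lambda/w).
\ee
The claims for $\fh$ follow from $\phi(a)\leq Ca^2$ and Lemma~\ref{phi-lem}.

For slabs the argument is the same. The middle operator is now
$e^{\lambda\sum_xq_x}e^{-t\cH_L}$, whose norm is at most
$e^{CL\lambda^2/t}\|e^{-t\cH_L}\|$ by~\eqref{gd}. This gives
$\fv(3t,\lambda)\leq\tfrac12\fv(t,\lambda)+C\lambda^2$.
\end{proof}

\subsection{Exponential decay}

\begin{proposition}\label{exp-prop}
Suppose that $\kappa(\om)=0$ for all ergodic $\om\in\cG$. Then there are
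$t,c,C>0$ such that the following holds for all large $L$ and all large
multiples $\beta$ of $6t$. The loop through any given point has diameter at
least $r$ with $\PP_{L,\beta}$-probability at most $Ce^{-cr}$.
\end{proposition}

\begin{proof}
Let $\lambda$ be large. By Proposition~\ref{cross-prop} we may choose powers
$w,t$ of $3$, fixing first the ratio $t/w$ and then $w$, such that
\[
4w\,\fv(t,\lambda)/t\leq1\quad\mbox{and}\quad3t\,\fh(w,\lambda)/w\leq1.
\]
We consider two types of events: horizontal crossings of $w\times3t$ boxes,
and vertical crossings of $4w\times t$ boxes. Fix one type, and write
$w'\times t'$ for the dimensions. Let $\chi$ be the indicator that all
$\beta/t'$ boxes in a column are crossed. By~\eqref{pressure} and Markov's
inequality, for large $\beta$,
\[
\|\cS_{w'}[\chi]\|\leq\Lambda^{w'}e^{(2-\lambda)\beta/t'}.
\]

We now argue as in the chessboard estimate of~\cite{fils}. By H\"older's
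inequality for Schatten norms, with $p=L/w'$, the probability that $\chi=1$ in
$k$ given disjoint columns is at most
$(\|\cS_{w'}[\chi]\|_p/\Lambda^{w'})^k$. Using
$\|\cdot\|_p\leq\|\cdot\|^{1-2/p}\|\cdot\|_2^{2/p}$ and~\eqref{hs}, this is at
most $e^{(3-\lambda)k\beta/t'}$ for large $L$. Next take $k$ boxes whose
columns are pairwise equal or disjoint, and whose rows belong to a partition of
the time-circle into $\beta/t'$ equal parts. H\"older's inequality for the
operators $\cU_{t'}$ bounds the probability that they are all crossed by a
product over the rows. Each factor is the probability, raised to the power
$t'/\beta$, that the pattern of that row is repeated in every row. Hence
\be\label{chess}
\PP(\mbox{all $k$ boxes are crossed})\leq e^{(3-\lambda)k}.
\ee

Divide the torus into a grid of cells with height $t$ and width between $w$
and $2w$. Call a cell \emph{bad} if some loop meets it and leaves the box
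obtained by adding $w$ slices on each side and time $t$ above and below. This
forces a crossing of one of four boxes of the types above. Among any $k$ bad
cells we can find $k/100$ whose crossed boxes are positioned as required
for~\eqref{chess}. So $k$ given cells are all bad with probability at most
$4^ke^{(3-\lambda)k/100}$. A loop of large diameter $r$ yields a self-avoiding
path of at least $cr$ bad cells. For $\lambda$ large enough, summing over such
paths gives the claim.
\end{proof}

\section{Vanishing of the stiffness}\label{vanish-sec}

The aim of this section is the following result.

\begin{theorem}\label{vanish-thm}
If $n\geq3$, then $\kappa(\om)=0$ for every ergodic $\om\in\cG$.
\end{theorem}

We fix such an $\om$, and restrict $N$ to a sequence along which $\tilde\mu_N$
converges vaguely to a measure $\tilde\mu$.

\subsection{Approximating Markov chains}
The state $\om$ need not be a limit state, so we first give it a loop
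representation. Let $\cD$ be the algebra of local observables which are
diagonal in the charge basis. The off-diagonal part of $-h_x$ is a combination,
with positive coefficients, of two-site matrix units. We call these
\emph{moves}. Let $\cA_0$ be the closed algebra generated by $\cD$ and the
moves; it is invariant under $\alpha_t$.

\begin{lemma}\label{approx-lem}
There are multiples $L_k$ of $k!$, and real $U_k\in\cD$ supported on $r_k$
consecutive slices with $r_k\|U_k\|\leq1/k$, such that the following holds. Let
$\psi_k$ be the normalized sum of the Perron--Frobenius ground states of
$\cH^{(k)}=\cH_{L_k}+\sum_x\tau_xU_k$. Then
$\el\psi_k,A\psi_k\er\to\om(A)$ for all local $A\in\cA_0$.
\end{lemma}

\begin{proof}
Let $d_1,d_2,\dotsc$ enumerate the indicators of cylinder sets. By ergodicity,
\[
U=\sum_{i\leq k}\Big(\frac1r\sum_{x=1}^r\tau_xd_i-\om(d_i)\Big)^2
\]
satisfies $\om(U)\leq1/k$ for large $r$. Let $U_k$ be a small positive multiple
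of $U$. Use $\om$ as a trial state for $\cH^{(k)}$, recalling that it minimizes
the mean of $h_0$. For $L_k$ large this gives
$\el\psi_k,U\psi_k\er\leq2/k$ and $\el\psi_k,h_0\psi_k\er\leq\om(h_0)+2/k$. So
every limit point of these states lies in $\cG$, and has the same restriction
$\pi$ to $\cD$ as $\om$. It remains to show that $\pi$ determines such a state
on $\cA_0$.

For a move $O$, define the measure $\pi_O(d)=\pi(O^*dO)$. We claim that
$\pi_O\ll\pi$. Shift $\cH^{(k)}$ so that its lowest eigenvalue is zero, and let
$\cH'$ be obtained from it by omitting the terms which touch the two sites of
$O$. The omitted terms have total norm at most $C$. For $0<\eps\leq1$ we have,
entry by entry,
\[
\psi_k=e^{-\eps\cH^{(k)}}\psi_k\geq c\eps\,Oe^{-\eps\cH'}\psi_k\geq0,
\]
and also $\|e^{-\eps\cH'}\psi_k-\psi_k\|\leq C\eps$. Thus
$\|d\psi_k\|\geq c\eps(\|dO\psi_k\|-C\eps)$ for each indicator $d\in\cD$. This
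gives $\pi_O(d)\leq C\pi(d)^{1/2}$, which proves the claim. Let
$r_O=(d\pi_O/d\pi)^{1/2}$.

Consider any state in $\cG$ with restriction $\pi$. In its {\sc gns} space,
identify the closure of $\cD\Om$ with $L^2(\pi)$, and let $g_O$ be the
projection of $O\Om$ onto it. For indicators $d$ we have
$|\el\Om,dO\Om\er|^2\leq\pi(d)\pi_O(d)$, so $|g_O|\leq r_O$ by martingale
convergence. On a long interval, consider the vector whose entries are the
square roots of the probabilities under $\pi$. It has the same diagonal
expectations as our state, and by Cauchy--Schwarz it gives each move $O$ an
expectation of at least $\int r_O\,d\pi$. Since our state minimizes the energy,
$\mathrm{Re}\int g_O\,d\pi=\int r_O\,d\pi$ for all $O$, and so $g_O=r_O$. As
$\|O\Om\|=\|r_O\|_2$, in fact $O\Om=r_O$. Finally $Od=(OdO^*)O$ for $d\in\cD$,
where $OdO^*\in\cD$. Hence $L^2(\pi)$ is invariant under $\cA_0$, and the
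action on it is determined by $\pi$.
\end{proof}

Let $\s_t$ be the spin configuration at time $t$, in the charge basis. Weight
the labelled loop measure $\PP_{L_k,\beta}$ by
$\exp(-\int_0^\beta\sum_x\tau_xU_k(\s_t)dt)$, and let $\PP_k$ be the limit as
$\beta\to\oo$. It is invariant under translations and time-reflection. Under
$\PP_k$ the process $(\s_t)$ is a stationary, reversible, finite Markov chain,
namely the ground-state transform of $\cH^{(k)}$ by $\psi_k$. Given $\s_0$, the
labelled configurations at negative and positive times are independent.

\begin{lemma}\label{P-lem}
The following hold as $k\to\oo$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For $d_1,\dotsc,d_r\in\cD$ and $t_1<\dots<t_r$,
\[
\EE_k\Big[\prod_id_i(\s_{t_i})\Big]\to
\el\Om,d_1e^{-(t_2-t_1)H}d_2\cdots e^{-(t_r-t_{r-1})H}d_r\Om\er.
\]
\item For $w,t\geq1$, the mean numbers of horizontal and vertical crossings of
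a $w\times t$ box are at most $Ct/w+o(1)$ and $Cw/t+o(1)$, respectively.
\item The conditional law, given $\xi$, of the labels of the loops through any
fixed finite set of points converges in probability to the uniform law.
\end{enumerate}
\end{lemma}

\begin{proof}
By Duhamel's formula and the Lieb--Robinson bound, the real-time dynamics of
$\cH^{(k)}$ converges to $\alpha_t$ in norm on local observables. So real-time
correlations converge, by Lemma~\ref{approx-lem}. Now (i) follows from
$e^{-tE}=\int e^{isE}\frac{t\,ds}{\pi(t^2+s^2)}$, valid for $E\geq0$.

At finite $\beta$ the weighted measure has density at most $e^{2L_k\beta/k}$.
By Jensen's inequality, the mean of any variable $\Xi$ under it is therefore at
most
\be\label{jensen}
\log\EE[e^\Xi]+2L_k\beta/k.
\ee
Together with~\eqref{pressure} and Proposition~\ref{cross-prop} this gives
(ii). If the side to be crossed is not a power of $3$, we first shorten it.

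For (iii), let $|\ell|$ denote the vertical length of $\ell$, and let
$r=2\zeta^{-1}\log n$. Then
\[
\frac{\tr\,e^{-\beta\cH_L^\zeta}}{\cZ_{L,\beta}}
=\EE\Big[\prod_\ell\frac{n-2+2\cosh(\zeta|\ell|)}n\Big]
\geq\EE\Big[\exp\Big(\frac\zeta2\sum_{\ell:|\ell|\geq r}|\ell|\Big)\Big].
\]
By Lemma~\ref{ms-lem} with $B=\one$, for large $L$ we have
$E_L-E^\zeta_L\leq CL\zeta^{1+\alpha/3}$. So by~\eqref{jensen}, the loop
through a given point has $|\ell|\geq r$ with $\PP_k$-probability at most
$C\zeta^{\alpha/3}+o(1)$. Combining this with (ii), we see that the loops in
question lie in a large fixed box with probability close to one, for all large
$k$. Changing the labels of loops in this box changes the weight by a factor
$1+O(1/k)$. This proves (iii).
\end{proof}

\subsection{Rigidity}
In the rest of this section we measure time in units of $N$. Thus
$Y_t=Y(\s_{Nt})$, and $P_t=e^{-t\cL}$ denotes the semigroup of $(\s_{Nt})$.
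Norms $\|\cdot\|_p$ refer to $\PP_k$. By~\eqref{twist} we have
$\EE_k[e^{\theta(Y_t-Y_0)}]\leq e^{C\theta^2t}$ for real $|\theta|\leq cN$, and
hence
\be\label{fourth}
\|Y_t-Y_0\|_4\leq C\sqrt t\quad\mbox{for }t\geq1/N.
\ee
Define
\[
X_s=Y_0-2Y_s+Y_{2s},\qquad
\mathcal R(s)=s^{-2}\big\|\EE_k[X_s^2\mid\s_0]-2\kappa s\big\|_1.
\]

\begin{proposition}\label{rigid-prop}
We have that
\[
\lim_{M\to\oo}\limsup_{N\to\oo}\limsup_{k\to\oo}
\frac1M\sum_{j=M}^{2M}\mathcal R(4^{-j})=0.
\]
\end{proposition}

We first prove a law of large numbers for microscopic increments. For $T\geq1$
let
\[
G=\frac NT\,\EE_k\big[(Y_{T/N}-Y_0)^2\mid\s_0\big],\qquad
\kappa_T=\int\frac{1-e^{-TE}}{TE}\,\mu_\om(dE).
\]
Note that $\kappa_T\downarrow\kappa$ as $T\to\oo$, and that $\|G\|_2\leq C$
by~\eqref{fourth}.

\begin{lemma}\label{lln-lem}
For each $t>0$ we have $\lim_{N}\lim_{k}\|P_tG-\kappa_T\|_2=0$.
\end{lemma}

\begin{proof}
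By Lemma~\ref{P-lem}(i), the limit in $k$ is
$\|e^{-tNH}\Phi-\kappa_T\Om\|$, where
\[
\Phi=\tfrac NT\,[Y,[Y,e^{-TH}]]\,\Om.
\]
We have $\|\Phi\|\leq C$ and $\el\Om,\Phi\er\to\kappa_T$. Let $\Pi_\eta$ be the
spectral projection of $H$ on $[0,\eta]$. It suffices to show that, for each
$\eta>0$, the distance from $\Pi_\eta\Phi$ to $\CC\Om$ is at most
$C_T\eta+o(1)$.

Put $I=\sqrt N\sum_xg_xj_x$. By Duhamel's formula,
\be\label{duhamel}
T\Phi=\int_0^Te^{-rH}N[Y,[H,Y]]\Om\,dr
-2\iint_{r+r'\leq T}e^{-rH}Ie^{-r'H}I\Om\,dr\,dr',
\ee
with $r,r'\geq0$. Since $\om$ is ergodic, the mean ergodic theorem gives
\be\label{erg}
\textstyle\sum_xNg_x^2\,(\tau_xA)\Om\to\om(A)\Om
\ee
for every quasi-local $A$. This takes care of the first term
in~\eqref{duhamel}.

For the second term, \eqref{twist} with imaginary $\theta$, and $H\geq0$, give
$\pm\theta I\leq H+C\theta^2$ for all $\theta>0$. Hence
\be\label{low}
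\|\Pi_\eta I\Pi_\eta\|\leq C\sqrt\eta.
\ee
For a smooth function $\chi$, bounded together with its derivatives, write
$\chi(E)/(1+E^2)=\int\beta_\chi(t)e^{itE}dt$. The function $\beta_\chi$ decays
rapidly. Define
\[
j^\chi=\int\beta_\chi(t)\Big(1-\frac{d^2}{dt^2}\Big)\alpha_t(j_0)\,dt,\qquad
I^\chi=\sqrt N\sum_xg_x\tau_xj^\chi.
\]
Thus $I^\chi$ is obtained from $I$ by multiplying each matrix element by the
value of $\chi$ at the energy transferred. Choose $\chi$ equal to $e^{-r'E}$ on
$[0,\oo)$, with derivatives bounded uniformly in $r'\leq T$. Then
$e^{-r'H}I\Om=I^\chi\Om$. Let $\chi'$ be a fixed smooth function of $E/\eta$,
equal to $1$ for $E\leq-3\eta$ and to $0$ for $E\geq-2\eta$. Then
$I^{\chi'}\Om=0$, and
\[
\Pi_\eta Ie^{-r'H}I\Om=\Pi_\eta[I^{\chi'},I^\chi]\Om
+\Pi_\eta(I-I^{\chi'})\Pi_{5\eta}e^{-r'H}I\Om.
\]

Between the projections in the last term, $\chi'$ may be replaced by a smooth,
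compactly supported function of $E/\eta$. Its Fourier transform has $L^1$-norm
independent of $\eta$, so by~\eqref{low} this term has norm at most $C\eta$. By
the Lieb--Robinson bound, $A=\sum_y[j^{\chi'},\tau_yj^\chi]$ converges
absolutely, uniformly in $r'$. Hence
$[I^{\chi'},I^\chi]=\sum_xNg_x^2\tau_xA+o(1)$ in norm, and~\eqref{erg}
completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid-prop}]
We use a martingale approximation in the spirit of Kipnis and
Varadhan~\cite{kv}. Let $y=P_\eps Y$ and $b=-\cL y$, and write $y_t$, $b_t$ for
their values along the chain. In this proof $o(1)$ denotes a quantity which
vanishes when $k\to\oo$, then $N\to\oo$, and then $\eps\to0$.

Let $\G(f,f')=f\cL f'+f'\cL f-\cL(ff')$ be the carr\'e du champ, and
$\G(f)=\G(f,f)$. Then $\mathcal M_t=y_t-y_0-\int_0^tb_r\,dr$ is a martingale,
whose predictable quadratic variation has density $\G(y)$. If $\varphi$ is
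continuous and $E\varphi(E)$ is bounded, then
$2\el Y,\cL\varphi(\cL)Y\er\to\int\varphi\,d\tilde\mu$ as $k\to\oo$ and then
$N\to\oo$. So Proposition~\ref{mu-prop} gives
\be\label{energy}
\begin{gathered}
\|\G(y)\|_1+\|\G(b)\|_1+\|b\|_2^2\leq C+o(1),\\
\sup_{t\leq2s}\|\G(b-P_tb)\|_1\leq\eta(s)^2+o(1),
\end{gathered}
\ee
where $\eta(s)^2=\int(1-e^{-2sE})^2E^2\tilde\mu(dE)$ decreases to $0$ as
$s\to0$.

We first claim that, for each $t>0$,
\be\label{qv}
\Big\|\int_0^tP_r\G(y)\,dr-\kappa t\Big\|_1=o(1).
\ee
Let $\delta=T/N$. The difference $Y_\delta-Y_0-\mathcal M_\delta$ is the sum of
$\int_0^\delta b_r\,dr$, which has norm $O(\delta)$, and the increment of
$Y-y$. As $k\to\oo$, the mean square of the latter tends to
\[
\delta\int\frac{1-e^{-\delta E}}{\delta E}
\big[1-(2e^{-\eps E}-e^{-2\eps E})\big]\tilde\mu_N(dE)
=\delta\big(\kappa_T-\kappa+o(1)\big).
\]
By Cauchy--Schwarz,
\[
\Big\|G-\frac1\delta\int_0^\delta P_r\G(y)\,dr\Big\|_1
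\leq C\sqrt{\kappa_T-\kappa}+o(1).
\]
Applying $\int_0^tP_r\,dr$, using Lemma~\ref{lln-lem}, and letting $T\to\oo$,
we obtain~\eqref{qv}.

Since $\|Y-y\|_2\leq C\sqrt\eps$ by~\eqref{fourth}, we may replace $Y$ by $y$
in $X_s$ at a cost $o(1)$. Let $\varphi=-1$ on $(0,s]$ and $\varphi=1$ on
$(s,2s]$. Then
\[
y_0-2y_s+y_{2s}=X'+X'',\quad
X'=\int_0^{2s}\varphi\,d\mathcal M,\quad
X''=\int_0^{2s}\varphi(t)b_t\,dt.
\]
By~\eqref{qv}, $\EE_k[(X')^2\mid\s_0]=2\kappa s+o(1)$ in $L^1$. Next,
$\|b_s-b_0\|_2^2\leq s\|\G(b)\|_1$, so $\|X''\|_2^2\leq Cs^3+o(1)$. For the
cross term, note that $P_{t-r}b$ evaluated along the chain is a martingale in
$r\leq t$. Hence
\[
\EE_k[X'X''\mid\s_0]
=\iint_{0<r<t<2s}\varphi(r)\varphi(t)\,P_r\G(y,P_{t-r}b)\,dr\,dt.
\]
By~\eqref{energy}, replacing $P_{t-r}b$ by $b$ costs at most
$Cs^2\eta(s)+o(1)$ in $L^1$. What remains is $s^2\Psi(s\cL)\G(y,b)$, where
\[
\Psi(E)=-\int_0^1re^{-rE}dr+\int_1^2(2-r)e^{-rE}dr.
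\]
Altogether,
\be\label{R-bound}
\mathcal R(s)\leq2\|\Psi(s\cL)\G(y,b)\|_1+C\eta(s)+Cs+o(1).
\ee
The purpose of taking a second difference is that $\Psi(0)=0$, so that
$|\Psi(E)|\leq C\min(E,1/E)$.

Let a bar denote the operator $t^{-1}\int_0^tP_r\,dr$ with $t=4^{-3M}$. The
operator $\Psi(s\cL)$ is bounded on $L^1$, and $\Psi(s\cL)(1-P_r)$ has norm at
most $Cr/s$ there. So for $s\geq4^{-2M}$ we may replace $\G(y,b)$ by
$\bar\G(y,b)$ in~\eqref{R-bound}, at a cost $C4^{-M}+o(1)$. By Cauchy--Schwarz,
pointwise,
\[
|\bar\G(y,b)|\leq\sqrt{\kappa\,\bar\G(b)}
+\sqrt{|\bar\G(y)-\kappa|\,\bar\G(b)}.
\]
Using~\eqref{energy} and~\eqref{qv}, we may thus write
$\bar\G(y,b)=\gamma+\gamma'$ with $\|\gamma\|_2\leq C+o(1)$ and
$\|\gamma'\|_1=o(1)$. The spectral theorem gives
$\sum_j\|\Psi(4^{-j}\cL)\gamma\|_2^2\leq C\|\gamma\|_2^2$. Hence the average in
the proposition is at most $C(M^{-1/2}+\eta(4^{-M})+4^{-M})+o(1)$.
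\end{proof}

\subsection{The label-observable}
So far in this section we have not used that $n\geq3$.
Theorem~\ref{vanish-thm} follows on comparing Proposition~\ref{rigid-prop} with
the next result.

\begin{proposition}\label{lower-prop}
If $n\geq3$ and $\kappa>0$, then there is $c>0$ such that, for all small $s$,
\[
\liminf_{N\to\oo}\liminf_{k\to\oo}\big[\mathcal R(s)+\mathcal R(4s)\big]\geq c.
\]
\end{proposition}

\begin{proof}
We now measure space, too, in units of $N$. We take $N$ large depending on $s$,
and we omit errors which vanish as $k\to\oo$. For fixed $N$ all the variables
below are bounded, and involve only loops through a fixed finite set of points.
So by Lemma~\ref{P-lem}(iii) we may treat the labels as independent and uniform
given $\xi$.

Let $W_\ell(t)$ be the sum of the values of $f$ at the points where $\ell$
meets time $t$, with signs given by the vertical direction of $\ell$. Then
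\[
Y_t=\sum_\ell\epsilon_\ell W_\ell(t),\qquad
X_s=\sum_\ell\epsilon_\ell w_\ell(s),
\]
where $w_\ell(s)=W_\ell(0)-2W_\ell(s)+W_\ell(2s)$. Conditioning on $\xi$ and
using~\eqref{fourth}, we get
\be\label{w-upper}
\EE_k\Big[\sum_\ell(W_\ell(t)-W_\ell(0))^2\Big]\leq Ct,\qquad
\EE_k\Big[\Big(\sum_\ell w_\ell(s)^2\Big)^2\Big]\leq Cs^2.
\ee
On the other hand $\EE_k[X_s^2]$ tends to
$\int(3-4e^{-sE}+e^{-2sE})E^{-1}\tilde\mu(dE)$, which is asymptotic to
$2\kappa s$ as $s\to0$. So for small $s$,
\be\label{w-lower}
\EE_k\Big[\sum_\ell w_\ell(s)^2\Big]\geq\kappa s.
\ee

Fix a small $\delta\in(0,1)$ and let $\cB=[-3,3]\times[-\delta s,0]$. Let $\cN$
be the number of vertical crossings of $\cB$, and $\cN_\ell$ the number of
these which belong to $\ell$. We claim that
\be\label{Sigma}
\Sigma=\sum_{\ell:\cN_\ell\geq1}\big(w_\ell(s)^2+w_\ell(4s)^2\big)
\quad\mbox{satisfies}\quad\EE_k[\Sigma]\geq cs.
\ee
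By Lemma~\ref{P-lem}(ii), the probability that one of the boxes
$\pm[1,2]\times[-s,3s]$ is crossed horizontally is at most $Cs$.
By~\eqref{w-upper} this event contributes at most $Cs^{3/2}$
to~\eqref{w-lower}. On its complement, follow a loop with $w_\ell(s)\neq0$,
starting in $(-1,1)\times[0,2s]$, until it leaves
$[-3,3]\times(-\delta s,2s+\delta s)$. It leaves through the bottom, through
the top, or not at all. In the first case $\cN_\ell\geq1$, and the second case
is the mirror image of the first in the line $t=s$. These two cases contribute
at most $2\EE_k[\Sigma]$.

In the third case we use
$w_\ell(s)^2\leq6(W_\ell(0)^2+W_\ell(s)^2+W_\ell(2s)^2)$. By stationarity the
contribution is at most $18\,\EE_k[\sum'W_\ell(0)^2]$, where the sum is over
loops in $[-3,3]\times\RR$ which meet time $0$ and have height less than $4s$.
For such loops $W_\ell(0)=w_\ell(4s)$. So those reaching time $-\delta s$ are
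counted in $\Sigma$, and by symmetry those reaching time $\delta s$ contribute
equally. The remaining ones have $W_\ell(\delta s)=0$, and contribute at most
$C\delta s$ by~\eqref{w-upper}. Hence
\[
\kappa s\leq38\,\EE_k[\Sigma]+C\delta s+Cs^{3/2},
\]
which gives~\eqref{Sigma} for $\delta$ and $s$ small.

We now define the observable
\[
B=\frac1\cN\sum_\ell\cN_\ell\Big(\epsilon_\ell^2-\frac2n\Big),
\]
with the convention $0/0=0$. This is the fraction of the crossings of $\cB$
which are charged, minus its mean. It is determined by the labelled
configuration at times $t\leq0$, and satisfies $|B|\leq1$ and $\EE_k[B]=0$. By
the Markov property,
\be\label{B-upper}
\EE_k\big[B(X_s^2+X_{4s}^2)\big]\leq s^2\mathcal R(s)+16s^2\mathcal R(4s).
\ee
On the other hand, averaging over the labels gives
\be\label{B-lower}
\begin{split}
\EE_k\big[B(X_s^2+X_{4s}^2)\big]
&=\frac2n\Big(1-\frac2n\Big)\EE_k\Big[\sum_\ell\frac{\cN_\ell}\cN
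\big(w_\ell(s)^2+w_\ell(4s)^2\big)\Big]\\
&\geq\frac2n\Big(1-\frac2n\Big)\EE_k[\Sigma/\cN].
\end{split}
\ee
The prefactor is positive since $n\geq3$. By H\"older's inequality,
\[
\EE_k[\Sigma]^3\leq\EE_k[\Sigma/\cN]\;\EE_k[\cN]\;\EE_k[\Sigma^2].
\]
Here $\EE_k[\cN]\leq C/(\delta s)$ by Lemma~\ref{P-lem}(ii), and
$\EE_k[\Sigma^2]\leq Cs^2$ by~\eqref{w-upper}. With~\eqref{Sigma} this gives
$\EE_k[\Sigma/\cN]\geq cs^2$. Comparing~\eqref{B-upper} and~\eqref{B-lower}
completes the proof.
\end{proof}

\section{The massive case}\label{three-sec}

Let $n\geq3$. By Theorem~\ref{vanish-thm}, the conclusion of
Proposition~\ref{exp-prop} holds. Below, $\beta\to\oo$ through the values
allowed there.

\begin{proof}[Proof of Theorem~\ref{thm-3}]
For (i), insert $g\in SO(n)$ at every site at time $0$. A loop winding $k$
times around the time-circle then has weight $\tr\,g^k$, which equals $n$ if
$k=0$ and always has modulus at most $n$. The average over $g$ is the
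projection $\Pi$ onto the singlets. Hence
\[
\tr\big((1-\Pi)e^{-\beta\cH_L}\big)/\cZ_{L,\beta}
\leq2\,\PP(\mbox{some loop winds in time})\leq CLe^{-c\beta}.
\]
Letting $\beta\to\oo$ gives $\D_L\geq c$, so all ground states are singlets.

By Perron--Frobenius, the ground space is spanned by vectors with non-negative
entries and disjoint supports in the standard basis. Each of them has positive
overlap with $(\sum_a|a\er)^{\otimes V}$. Being a singlet, it then has positive
overlap with $|1\er^{\otimes V}$. So there is only one such vector.

For (ii), the correlation is the $\PP$-mean of a bounded variable. This
variable is obtained by cutting the loops at time $0$ in the two supports, and
contracting $A\otimes\tau_xB$ along the resulting arcs. If no loop meets both
supports, the contraction factorizes. The first factor is then an
$SO(n)$-invariant linear functional of $A$, so it vanishes. The complementary
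event has probability at most $C_{A,B}\,e^{-c|x|}$.

For (iii) we use the standard basis, so that loops have colours. Let $\cO_x$ be
the set of loops of diameter less than $L/8$ which, at time $0$, meet each of
the intervals $(x-L/4,x]$ and $(x,x+L/4]$ an odd number of times. For a colour
$a$, let $\eta_a(x)=\pm1$ according as the number of loops of colour $a$ in
$\cO_x$ is even or odd. With probability tending to one as $L\to\oo$, all loops
meeting time $0$ have diameter less than $L/8$. On this event
\be\label{eta}
\eta_a(x-1)\eta_a(x)=(-1)^{\#\{i\,:\,(x,i)\text{ has colour $a$ at time }0\}},
\ee
and consequently $\prod_a\eta_a(x)=(-1)^{mx}\prod_a\eta_a(0)$. Put
\[
D=\prod_{a=1}^n\mathrm{sgn}\Big(\sum_{y=1}^r\eta_a(0)\eta_a(y)\Big).
\]
By~\eqref{eta} this is a function of the colours in the slices $1,\dotsc,r$,
that is, a local diagonal observable.

We claim that $\bar\eta_a=r^{-1}\sum_{y=1}^r\eta_a(y)$ is positive with
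probability tending to one as $r\to\oo$, uniformly in large $L$ and $\beta$.
Indeed,
\[
\EE[\eta_a(y)\mid\xi]=(1-2/n)^{|\cO_y|}\geq3^{-|\cO_y|},
\]
and $\EE|\cO_y|\leq C$ by Proposition~\ref{exp-prop}. By the inequalities of
Jensen and Markov, $\EE[\bar\eta_a\mid\xi]\geq3^{-C/\eps}$ with probability at
least $1-\eps$. Moreover, the conditional variance of $\bar\eta_a$ has mean at
most $r^{-2}\sum_{y,y'}\PP(\cO_y\cap\cO_{y'}\neq\varnothing)\leq C/r$. The
claim follows.

So, for $r$ fixed large enough, $\tau_xD=\prod_a\eta_a(x)$ with probability at
least $9/10$ for each $x$. For odd $m$ this gives
$(-1)^x\om(D\,\tau_xD)\geq\tfrac12$. In the {\sc gns} representation of $\om$,
the averages $M^{-1}\sum_{x=1}^M(-1)^x\tau_xD$ converge strongly to a central
element $\bar D$ with $\|\bar D\|\leq1$, which changes sign under $\tau_1$. The
states $\om_\pm=\om((1\pm\bar D)\,\cdot\,)$ are ground states, they are
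interchanged by $\tau_1$, and $\om_+(D)-\om_-(D)\geq1$.
\end{proof}

\section{Discussion}\label{disc-sec}

\subsection{The case $n=2$}
Theorem~\ref{thm-2} does not identify the decay exponent of the Heisenberg
chain, which is expected to be $1$ for every half-odd-integer spin. Nor do we
prove Haldane's conjecture for integer spin. However, the spin gap in
Theorem~\ref{thm-3} used $n\geq3$ only through the prefactor
in~\eqref{B-lower}. Together with Theorem~\ref{thm-2}(i), this shows that a
uniform spectral gap for integer $S$ would follow from the vanishing of the
stiffness in all ergodic ground states.

\subsection{The case $n\geq3$}
Theorem~\ref{thm-3} makes no claim about excitations among the singlets. We do
not expect these to be gapped throughout the family~\eqref{ham}, since a
two-leg ladder should pass through a transition between a dimerized and a
uniform phase as its rungs are strengthened. For the $O(n)$-invariant chain,
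dimerization is expected for all $u<1$. We used $u<\tfrac12$ for the spatial
transfer operator and for~\eqref{gd}, and the range $\tfrac12\leq u<1$ remains
open for small $n$.

\begin{thebibliography}{99}

\bibitem{affleck} I. Affleck, The quantum Hall effects, $\sigma$-models at
$\theta=\pi$ and quantum spin chains, \emph{Nucl. Phys. B} 257 (1985).

\bibitem{al} I. Affleck and E. H. Lieb, A proof of part of Haldane's
conjecture on spin chains, \emph{Lett. Math. Phys.} 12 (1986).

\bibitem{adw} M. Aizenman, H. Duminil-Copin and S. Warzel, Dimerization and
N\'eel order in different quantum spin chains through a shared loop
representation, \emph{Ann. Henri Poincar\'e} 21 (2020).

\bibitem{an} M. Aizenman and B. Nachtergaele, Geometric aspects of quantum spin
states, \emph{Comm. Math. Phys.} 164 (1994).

\bibitem{asano} T. Asano, Theorems on the partition functions of the Heisenberg
ferromagnets, \emph{J. Phys. Soc. Japan} 29 (1970).

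\bibitem{bjo} J. E. Bj\"ornberg, Fermionic observables in the transverse Ising
chain, arXiv preprint (2016).

\bibitem{bmnu} J. E. Bj\"ornberg, P. M\"uhlbacher, B. Nachtergaele and
D. Ueltschi, Dimerization in quantum spin chains with $O(n)$ symmetry,
\emph{Comm. Math. Phys.} 387 (2021).

\bibitem{br} J. E. Bj\"ornberg and K. Ryan, Dimerization in $O(n)$-invariant
quantum spin chains, preprint (2025).

\bibitem{bbl} J. Borcea, P. Br\"and\'en and T. M. Liggett, Negative dependence
and the geometry of polynomials, \emph{J. Amer. Math. Soc.} 22 (2009).

\bibitem{brat} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and
Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.

\bibitem{bglw} S. Bravyi, D. Gosset, Y. Liu and B. Wong, Efficient quantum
algorithm for Heisenberg spin systems, arXiv:2607.14401.

\bibitem{cosw} Y.-B. Choe, J. G. Oxley, A. D. Sokal and D. G. Wagner,
Homogeneous multivariate polynomials with the half-plane property,
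\emph{Adv. Appl. Math.} 32 (2004).

\bibitem{dhy} J. Ding, F. Huang and P. Yang, Exponential decay for the
two-dimensional Heisenberg model, arXiv:2611.04908.

\bibitem{dlm} H. Duminil-Copin, J.-H. Li and I. Manolescu, Universality for the
random-cluster model on isoradial graphs, \emph{Electron. J. Probab.} 23
(2018).

\bibitem{dls} F. J. Dyson, E. H. Lieb and B. Simon, Phase transitions in
quantum spin systems with isotropic and nonisotropic interactions,
\emph{J. Stat. Phys.} 18 (1978).

\bibitem{fils} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, Phase
transitions and reflection positivity I, \emph{Comm. Math. Phys.} 62 (1978).

\bibitem{haldane} F. D. M. Haldane, Continuum dynamics of the 1-D Heisenberg
antiferromagnet: identification with the $O(3)$ nonlinear sigma model,
\emph{Phys. Lett. A} 93 (1983).

\bibitem{kv} C. Kipnis and S. R. S. Varadhan, Central limit theorem for
additive functionals of reversible Markov processes and applications to simple
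exclusions, \emph{Comm. Math. Phys.} 104 (1986).

\bibitem{kt} T. Koma and H. Tasaki, Decay of superconducting and magnetic
correlations in one- and two-dimensional Hubbard models,
\emph{Phys. Rev. Lett.} 68 (1992).

\bibitem{li} J.-H. Li, Conformal invariance in the FK-representation of the
quantum Ising model and convergence of the interface to the SLE$_{16/3}$,
\emph{Probab. Theory Related Fields} 173 (2019).

\bibitem{li-ma} J.-H. Li and R. Mahfouf, Conformal invariance in the quantum
Ising model, arXiv:2112.04811.

\bibitem{lr} E. H. Lieb and D. W. Robinson, The finite group velocity of
quantum spin systems, \emph{Comm. Math. Phys.} 28 (1972).

\bibitem{lsm} E. H. Lieb, T. Schultz and D. Mattis, Two soluble models of an
antiferromagnetic chain, \emph{Ann. Phys.} 16 (1961).

\bibitem{ms} O. A. McBryan and T. Spencer, On the decay of correlations in
$SO(n)$-symmetric ferromagnets, \emph{Comm. Math. Phys.} 53 (1977).

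\bibitem{nsy} B. Nachtergaele, R. Sims and A. Young, Quasi-locality bounds for
quantum lattice systems I, \emph{J. Math. Phys.} 60 (2019).

\bibitem{oai-on} OpenAI, Exponential decay in two-dimensional classical $O(n)$
models, preprint, \texttt{github.com/openai/math} (2026).

\bibitem{oai-hal} OpenAI, The periodic spin-one Haldane gap, preprint,
\texttt{github.com/openai/math} (2026).

\bibitem{rt} C. Rayudu and J. Takahashi, Spectral gap of Lee--Yang
Hamiltonians, arXiv:2607.10765.

\bibitem{ryan} K. Ryan, The spin-1/2 Heisenberg XXZ chain and the Lorentz
mirror model with loop weight 2, arXiv:2608.21306.

\bibitem{sf} M. Suzuki and M. E. Fisher, Zeros of the partition function for
the Heisenberg, ferroelectric, and general Ising models,
\emph{J. Math. Phys.} 12 (1971).

\bibitem{toth} B. T\'oth, Improved lower bound on the thermodynamic pressure of
the spin 1/2 Heisenberg ferromagnet, \emph{Lett. Math. Phys.} 28 (1993).

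\bibitem{ueltschi} D. Ueltschi, Random loop representations for quantum spin
systems, \emph{J. Math. Phys.} 54 (2013).

\end{thebibliography}

\end{document}
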